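\documentclass[oneside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Roman{known}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\co}{\mathbb{C}}
\newcommand{\ze}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Differentiable rigidity of holomorphic foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A germ of holomorphic foliation at $(\co^2,0)$ of algebraic multiplicity $\nu$ is
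determined analytically, up to complex conjugation, by its $C^k$ type with
$k=\max(1,\nu-1)$, provided it has no formal first integral $\prod f_j^{\lambda_j}$ with
positive exponents. The value $\nu-1$ is optimal for every $\nu\ge3$. If the foliation has a
convergent first integral of this form, the conclusion holds with $k$ equal to four times the
Milnor number.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem on germs of singular holomorphic foliations at $(\co^2,0)$ is to find which
analytic invariants survive an equivalence that is not holomorphic. Its study goes back to the
following result of Camacho, Lins Neto and Sad on \emph{generalized curves}, the foliations with
no saddle-node in their reduction of singularities.

\begin{known}[\cite{CLS}]\label{thm-cls}
A foliation topologically equivalent to a generalized curve $\F$ is a generalized curve
equisingular to $\F$.
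\end{known}

Saddle-nodes may carry divergent separatrices, on which a homeomorphism has no evident action. Mol
and Rosas dealt with this for $C^\infty$ equivalences. Recall that a foliation is of
\emph{second type} if no saddle-node of its reduction has its weak separatrix in the exceptional
divisor.

\begin{known}[\cite{MolRosas}]\label{thm-mr}
If $\F$ and $\F'$ are $C^\infty$ equivalent, there is a bijection between their formal
separatrices under which corresponding finite unions are equisingular. If moreover $\F$ is of
second type, then $\F'$ is of second type and equisingular to $\F$.
\end{known}

For arbitrary foliations, Rosas proved that the algebraic multiplicity is a $C^1$ invariant and a
bilipschitz invariant \cite{Rosas10,Rosas16}. Its topological invariance is established in
\cite{GenzmerMol,CRS} under second type and convergence hypotheses.

All these invariants are discrete. We show that the whole analytic type is a differentiable
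invariant, and we find how many derivatives are needed. Let $\overline\F$ be the image of $\F$ by
$(x,y)\mapsto(\bar x,\bar y)$. It is a holomorphic foliation, $C^\infty$ equivalent to $\F$. We
call $\F$ \emph{elliptic} if it has a formal first integral
\begin{equation}\label{eq-ell}
f_1^{\lambda_1}\cdots f_n^{\lambda_n},\qquad n\ge1,\quad \lambda_j>0,
\end{equation}
where the $f_j\in\co[[x,y]]$ are irreducible and pairwise coprime. This class is thin. If the
reduction of $\F$ contains a dicritical component, a saddle-node, or a singularity whose eigenvalue
ratio is not real and negative, then $\F$ is not elliptic.

\begin{maintheorem}\label{thmA}
Let $\F$ be a non-elliptic germ of singular holomorphic foliation at $(\co^2,0)$, of algebraic
multiplicity $\nu$. If $\F'$ is $C^k$ equivalent to $\F$ and
\[k\ge\max(1,\nu-1),\]
then $\F'$ is analytically equivalent to $\F$ or to $\overline\F$.
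\end{maintheorem}

Thus $C^1$ is enough in multiplicities one and two. In every other multiplicity the bound is exact.

\begin{maintheorem}\label{thmB}
For each $\nu\ge3$ there are non-elliptic foliations $\F$ and $\F'$ of algebraic multiplicity $\nu$
that are $C^{\nu-2}$ equivalent, while $\F'$ is not even formally equivalent to $\F$ or to
$\overline\F$.
\end{maintheorem}

Elliptic foliations with a convergent first integral are rigid as well.

\begin{maintheorem}\label{thmC}
Let $\F$ be a singular foliation with Milnor number $\mu$, having a first integral \eqref{eq-ell}
in which the $f_j$ converge. Then the conclusion of Theorem \ref{thmA} holds for $k\ge4\mu$.
\end{maintheorem}

Elliptic foliations are generalized curves. So Theorem \ref{thmA} applies to every foliation for
which Theorem \ref{thm-mr} goes beyond Theorem \ref{thm-cls}, and it replaces equisingularity by
analytic equivalence with no second type hypothesis. Altogether we obtain:

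\begin{cor}\label{cor-main}
Let $\F$ be any singular foliation at $(\co^2,0)$, of algebraic multiplicity $\nu$.
\begin{enumerate}
\item A foliation $C^k$ equivalent to $\F$, with $k\ge\max(1,\nu-1)$, is equisingular to $\F$.
\item A foliation $C^\infty$ equivalent to $\F$ is analytically equivalent to $\F$ or to
$\overline\F$, except possibly when $\F$ is elliptic and its reduction contains a non-linearizable
saddle with irrational eigenvalue ratio.
\end{enumerate}
\end{cor}

We prove no rigidity statement in the exceptional case of (2), which requires small divisors, and
we do not claim that the bound $4\mu$ is optimal. For right equivalence of functions our method
does give the optimal bound (Corollary \ref{cor-functions}).

The closest earlier rigidity result that we know is due to Martinet and Ramis
\cite[Ch.~III, \S5]{MartinetRamis}: an orientation preserving $C^1$ conjugacy between non-periodic
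resonant germs of $(\co,0)$ is holomorphic. Through the holonomy, this gives the $C^1$ rigidity of
resonant saddles; see also the recent work of Ito and Sc\'ardua \cite{ItoScardua}. Smooth and
analytic equivalence of analytic sets were compared by Ephraim \cite{Ephraim}. Henry and
Parusi\'nski \cite{HP} and Fernandes and Ruas \cite{FR} used polar curves to detect moduli of plane
functions under bilipschitz equivalence.

The proof has a transverse part and a leafwise part. Sections \ref{sec-equiv} and \ref{sec-ell}
show that a $C^1$ equivalence of non-elliptic foliations is transversely holomorphic, up to
conjugation. In Section \ref{sec-slide} we make such an equivalence holomorphic by moving each
point along its leaf, for a complex time that solves a linear $\db$-equation. This is a Dolbeault
counterpart of the cohomological description of unfoldings by Mattei \cite{Mattei}. Section
\ref{sec-polar} estimates the right-hand side of that equation by division along polar curves.
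The three main theorems are proved in Sections \ref{sec-A}, \ref{sec-B} and \ref{sec-C}.

\section{Foliations and differentiable equivalences}\label{sec-equiv}

We write $z=(x,y)$, and $B(z,r)$ for a ball. Estimates hold near the origin, and $c,C$ denote
positive constants that may change from line to line.

Throughout, $\F$ is generated by a holomorphic vector field $v$ with an isolated zero at $0$, and
$\omega=i_v(dx\wedge dy)$. The algebraic multiplicity $\nu\ge1$ is the order of $v$. The Milnor
number $\mu$ is the codimension of the ideal generated by the components of $v$. This ideal
contains the $\mu$-th power of the maximal ideal, so
\begin{equation}\label{eq-loj}
|v(z)|\ge c|z|^{\mu}.
\end{equation}
A \emph{flow box} is a holomorphic chart $(T,Z)$ in which $v=\partial/\partial T$. For $s\in\co$,
we denote by $\exp(sv)(w)$ the point reached from $w$ by integrating $v$ along the segment $[0,s]$,
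when this is possible.

A \emph{$C^k$ equivalence} from $\F$ to $\F'$, with $k\ge1$, is a germ $\Phi$ of $C^k$
diffeomorphism of $(\co^2,0)$ taking leaves to leaves. Its differential takes tangent lines of $\F$
to tangent lines of $\F'$. The next lemma is \cite[Lemma 4.3]{Rosas10}.

\begin{lem}\label{lem-linear}
The map $d\Phi(0)$ is $\co$-linear or $\co$-antilinear.
\end{lem}

\begin{proof}
The map germ $v$ is finite, hence open. So every complex line is spanned by $v(z)$ for points $z$
arbitrarily near $0$, and $d\Phi(0)$ takes complex lines to complex lines. The complex structure
$J=d\Phi(0)^{-1}\circ i\circ d\Phi(0)$ therefore preserves every complex line, and so do its linear
and antilinear parts. The first is then a scalar and the second is zero. Hence $J=\pm i$.
\end{proof}

After replacing $\F'$ by its image under a linear or antilinear isomorphism, \emph{we assume from
now on that $d\Phi(0)=\id$}. Write $d\Phi=\partial\Phi+\db\Phi$ and set
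\[N=(\partial\Phi)^{-1}\circ\db\Phi .\]
This is a field of antilinear endomorphisms, of class $C^{k-1}$, with $N(0)=0$. If $\omega'$
defines $\F'$, then $\Phi^*\omega'=\alpha+\alpha\circ N$, where
$\alpha=\omega'(\Phi)\circ\partial\Phi$ has type $(1,0)$. Since $\Phi^*\omega'$ vanishes on $v$ and
on $iv$, both $\alpha$ and $\alpha\circ N$ vanish on $v$. Thus, outside the origin, $\alpha$ is a
non-zero multiple of $\omega$ and
\begin{equation}\label{eq-beta}
\omega\circ N=\beta\,\bar\omega
\end{equation}
for a continuous function $\beta$ with $|\beta|\le|N|$.

In flow boxes for $\F$ and $\F'$ we have $\omega=a\,dZ$ and $Z'\circ\Phi=h(Z)$. The form
$\Phi^*dZ'$ is proportional to $\omega+\beta\bar\omega$, so
\begin{equation}\label{eq-beltrami}
\beta\,\bar a/a=h_{\bar Z}/h_Z .
\end{equation}
The right-hand side depends only on $Z$. We conclude:

\begin{lem}\label{lem-integral}
The function $|\beta|$, extended by zero at the origin, is a continuous first integral of $\F$.
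\end{lem}

\begin{defn}
An equivalence is \emph{transversely holomorphic} if the maps $h$ that it induces in flow boxes
are holomorphic. For $\Phi$ this means that $\beta\equiv0$.
\end{defn}

\section{Elliptic foliations}\label{sec-ell}

To say that \eqref{eq-ell} is a first integral means that
$\omega\wedge\sum\lambda_j\,df_j/f_j=0$. By a \emph{saddle} we mean a non-degenerate singularity
whose eigenvalue ratio is real and negative. It is \emph{rational} or \emph{irrational} according
to this ratio. We use two theorems of Mattei and Moussu \cite{MM}. First, a saddle with periodic
holonomy is analytically linearizable. Second, a foliation with a non-constant first integral in
$\co[[x,y]]$ has a non-constant holomorphic one.

\begin{prop}\label{prop-ell}
If $\F$ has a continuous real first integral whose germ at $0$ is not constant, then $\F$ is
elliptic.
\end{prop}

The gluing in the third step below is a standard device; see \cite{Paul}, and \cite{FMR} for its
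use with real analytic Levi-flat foliations.

\begin{proof}
Let $\pi:(M,E)\to(\co^2,0)$ be a reduction of singularities with at least one blow-up. Lift the
first integral to a function $u$ on $M$, normalized to vanish on $E$.

\smallskip\noindent\emph{Step 1: the divisor is invariant and all singularities are saddles.}
Let $E_0$ be the open set of points of $E$ at which the germ of $u$ is zero. It contains the
dicritical components, since the leaves near them meet $E$. It contains the non-degenerate
singularities that are not saddles, since there a constant multiple of the local vector field has a
sink.

It also contains the saddle-nodes. Indeed, take a generator
$x^{p+1}\partial_x+(y+R)\partial_y$ with $\ord R\ge2$. For $x\neq0$ its flow acts on
$w=-1/(px^p)$ by $w\mapsto w+t$. On one of the two rays $\arg t=\pm3\pi/4$ we have
$|w+t|\ge|w|/\sqrt2$. Along that ray $x$ stays small and tends to $0$, while
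\[\frac{d|y|}{d|t|}\le-\frac{|y|}{\sqrt2}+C(|x|^2+|y|^2).\]
So the trajectory stays near the singularity and converges to it, and $u$ vanishes along it.

The set $E_0$ is closed. At a regular point of an invariant component this is clear in a flow box.
At a saddle, write the foliation as $x\,dy+\lambda y(1+A)\,dx=0$, with $\lambda>0$ and $A(0)=0$.
Suppose that $u$ vanishes near one point of the punctured $x$-axis. Then it vanishes near a circle
$\{|x|=r,\ y=0\}$. Along the leafwise lift of a radial path on which $|x|$ increases to $r$, the
modulus $|y|$ does not increase. Hence $u$ vanishes near the saddle.

As $E$ is connected and $E_0\ne E$, we get $E_0=\emptyset$. This proves the claim. In particular
$\F$ has finitely many separatrices $f_j=0$, all convergent.

\smallskip\noindent\emph{Step 2: the symmetries of $u$.}
On a germ of transversal at a regular point of $E$, let $G$ be the group of germs of
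biholomorphisms that preserve $u$. It contains the holonomy group, and holonomy transport
conjugates the groups $G$ along each component of $E$. Let $g\in G$. Suppose that $|g'(0)|\ne1$, or
that $g'(0)=1$ and $g\ne\id$. Then every point near $0$ converges to $0$ under iteration of $g$ or
of $g^{-1}$, inside a small disc; in the second case this is the Leau--Fatou flower theorem. This
contradicts $E_0=\emptyset$. Hence $g\mapsto g'(0)$ embeds $G$ in the unit circle, and $G$ is
abelian.

It follows that a rational saddle has periodic holonomy. So it has a first integral $x^py^q$ in
suitable coordinates, with $p,q$ coprime. The fibers of this function in a bidisc are connected, so
$u=u_0(x^py^q)$. Let $G_0$ be the group of germs preserving $u_0$. On a transversal $x=x_0$, the
group $G$ contains the rotation of order $q$ and commutes with it. Hence $G$ consists exactly of
the lifts of the elements of $G_0$ by $y\mapsto x_0^py^q$. The same holds on the other axis. Next
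to an irrational saddle the groups $G$ are infinite. Therefore the groups $G$ are either all finite
or all infinite.

\smallskip\noindent\emph{Step 3: gluing.}
Suppose they are finite. Extend the $G$-invariant holomorphic germs along the leaves, and at a
saddle take the $G_0$-invariant functions of $x^py^q$. This defines a locally constant sheaf of
holomorphic first integrals along $E$, whose stalks contain non-constant functions. Since $E$ is
simply connected, $\F$ has a non-constant holomorphic first integral. So it is elliptic.

Suppose they are infinite. Then $G$ preserves exactly one formal form
$(t^{-1}+a_0+a_1t+\cdots)\,dt$. For uniqueness, note that an element of $G$ preserving a form of
order $m\ge0$ satisfies $g'(0)^{m+1}=1$. If $G$ has an element of infinite order, its formal
linearization linearizes $G$, and this gives existence. Otherwise $G$ is an increasing union of
finite cyclic groups. Each of these preserves such a form, and the jets of these forms stabilize by
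the same remark.

Extend the positive multiples of this form along the leaves. We get closed logarithmic forms
defining the foliation, with coefficients in the formal completion of $\mathcal O_M$ along $E$.
They extend to the saddles, with positive residues on both separatrices. At a rational saddle one
pulls back the $G_0$-invariant form by $x^py^q$. At an irrational saddle one takes the form
$\lambda\,dx/x+dy/y+d\varphi$ given by formal linearization. Here the coefficients of $\varphi$, as
a series in either variable, converge on a fixed disc, because they solve successive linear
equations with a regular singular point. On a transversal this form is invariant by the holonomy of
the saddle, so by uniqueness it is one of the forms above.

By simple connectedness we obtain a global form $\Omega$ along $E$. Let $\lambda_j>0$ be its
residues on the separatrices. The form $\Omega-\pi^*\sum\lambda_j\,df_j/f_j$ has residues $c_D$
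only on the components $D$ of $E$. By the Camacho--Sad index formula, $(\sum c_DD)\cdot D'=0$ for
each component $D'$. The intersection form is negative definite, so all $c_D$ vanish. The
difference is thus a closed form without poles, hence the differential of a formal function along
$E$. By the theorem on formal functions, this function is $g\circ\pi$ with $g\in\co[[x,y]]$. Then
$e^{g}\prod f_j^{\lambda_j}$ is a first integral, and $e^g$ can be absorbed in $f_1$.
\end{proof}

Together with Lemma \ref{lem-integral}, this gives:

\begin{cor}\label{cor-transverse}
If $\F$ is not elliptic, every $C^1$ equivalence $\Phi$ from $\F$ to $\F'$ with $d\Phi(0)=\id$ is
transversely holomorphic.
\end{cor}

The following properties were mentioned in the introduction.

\begin{lem}\label{lem-cremer}
The reduction of an elliptic foliation has no dicritical component, and all its singularities are
saddles. If the foliation has no convergent first integral \eqref{eq-ell}, one of these saddles is
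irrational and not analytically linearizable.
\end{lem}

\begin{proof}
In an embedded resolution $\pi$ of $\prod f_j=0$, the first integral is formally a monomial with
positive exponents at each point. This proves the first assertion. The separatrices are then
convergent, so the first integral is $e^g\prod f_j^{\lambda_j}$, with convergent $f_j$ and formal
$g$. If the $\lambda_j$ are commensurable, there is a holomorphic first integral by \cite{MM}.
Otherwise some saddle is irrational. If it is linearizable, the uniqueness of the logarithmic form
shows that $g\circ\pi$ converges at that point. Then $g$ converges, since a formal series converges
whenever its composition with a holomorphic germ of maximal generic rank does \cite{MT}.
\end{proof}

\section{Moving an equivalence along the leaves}\label{sec-slide}

Let $\Theta$ be a transversely holomorphic $C^1$ equivalence from $\F'$ to $\F$. If $(T,Z)$ is a
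flow box of $v$, then $Z\circ\Theta$ is holomorphic. Hence, outside the origin,
\begin{equation}\label{eq-theta}
\db\Theta=(v\circ\Theta)\,\theta,\qquad\text{where locally }\ \theta=\db(T\circ\Theta).
\end{equation}
So $\theta$ is a continuous $(0,1)$-form on a punctured ball, $\db$-closed in the sense of
currents. For a function $\varphi\ge0$ put
\[I\varphi(z)=\int\frac{\varphi(\zeta)}{|z-\zeta|^{3}}\,dV(\zeta),\]
the integral being taken over a fixed small neighborhood of $0$.

\begin{lem}\label{lem-dbar}
Suppose that $\int_{B(0,r)}|\theta|\,dV=o(r)$. Then there is a $C^1$ function $s$ on a punctured
ball such that $\db s=-\theta$ and $|s|\le C(1+I|\theta|)$ almost everywhere.
\end{lem}

\begin{proof}
Use cut-off functions that vanish near $0$, equal $1$ outside $B(0,r)$ and have gradient $O(1/r)$.
Letting $r\to0$, the hypothesis shows that the integrable form $\theta$ is $\db$-closed across the
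origin. The Dolbeault lemma for currents gives a distribution $s$ with $\db s=-\theta$ near $0$.
Outside the origin $s+T\circ\Theta$ is locally holomorphic, so $s$ is $C^1$ there. Let $\chi$ be a
test function equal to $1$ near $0$. Then $\chi s$ is the convolution of
$\db(\chi s)=-\chi\theta+s\,\db\chi$ with the Bochner--Martinelli kernel, which is $O(|z|^{-3})$.
\end{proof}

\begin{lem}\label{lem-slide}
Let $s$ be a $C^1$ solution of $\db s=-\theta$ on a punctured ball. Suppose that, for all small
$z\neq0$, the point
\[\Psi(z)=\exp\big(s(z)v\big)\big(\Theta(z)\big)\]
is defined and satisfies $|z|^{3/2}\le|\Psi(z)|\le|z|^{1/2}$. Then $\Psi$ extends to an analytic
equivalence from $\F'$ to $\F$. The hypothesis on $\Psi$ holds if $s(z)=o(\log(1/|z|))$.
\end{lem}

\begin{proof}
Fix $z_0\ne0$ and a flow box at $\Theta(z_0)$. Near $z_0$, the map $\Psi$ is the composition of
\begin{equation}\label{eq-local}
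\big(T\circ\Theta+s-s(z_0),\ Z\circ\Theta\big)
\end{equation}
with the biholomorphism $\exp(s(z_0)v)$. So $\Psi$ is holomorphic and takes leaves into leaves. It
extends holomorphically to the origin, and the lower bound shows that $d\Psi(0)$ is invertible. For
the last assertion, $|v(w)|\le C|w|$ gives
$|w|e^{-C|t|}\le|\exp(tv)(w)|\le|w|e^{C|t|}$ as long as the right-hand side is small.
\end{proof}

\section{Polar curves and division}\label{sec-polar}

Choose linear coordinates such that $v(0,y)$ has order $\nu$. Then choose independent linear forms
$L_1,L_2$ such that the functions $v_j=L_j(v)$ satisfy $v_j(0,y)=y^\nu+\cdots$. The curves $v_j=0$
are polar curves of $\F$. By the Weierstrass preparation theorem,
\[v_j=U_j\prod_{i=1}^{\nu}\big(y-y_{ji}(x)\big),\qquad U_j(0)\neq0,\qquad |y_{ji}(x)|\le C|x| .\]
For small $x_0\ne0$ the roots $y_{ji}$ are holomorphic on $|x-x_0|<|x_0|/2$. So their derivatives
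are bounded, by Cauchy's inequality. Hence the functions
\[\rho(z)=\max_{i,j}|y-y_{ji}(x)|,\qquad \delta(z)=\min_{i,j}|y-y_{ji}(x)|\]
are Lipschitz, $\rho$ vanishes only at $0$, and
\begin{equation}\label{eq-rho}
\delta\le\rho\le C|z|,\qquad |v|\le C\rho^\nu,\qquad |dv|\le C\rho^{\nu-1},\qquad
|dv|\le C|v|/\delta .
\end{equation}

\begin{lem}\label{lem-potential}
If $0\le q<2$, then $\int_{B(z,r)}\delta^{-q}\,dV\le Cr^{4-q}$. If $p\in\{2,3\}$ and $0\le q<4-p$,
then
\[\int\frac{dV(\zeta)}{\delta(\zeta)^{q}|z-\zeta|^{p}}\le C,\qquad
\int\frac{dV(\zeta)}{|\zeta|^{1/2}\delta(\zeta)^{q}|z-\zeta|^{p}}\le \frac{C}{|z|^{1/2}} .\]
\end{lem}

\begin{proof}
For the first bound, integrate $\sum|y-y_{ji}(x)|^{-q}$ in $y$ and then in $x$. The second follows
by summing over dyadic shells around $z$. For the third, use
$|z|^{1/2}\le|\zeta|^{1/2}+|z-\zeta|^{1/2}$ and
$|\zeta|^{-1/2}|z-\zeta|^{1/2-p}\le|\zeta|^{-p}+|z-\zeta|^{-p}$, and apply the second bound at $z$
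and at $0$.
\end{proof}

The next lemma is an elementary instance of division with loss of derivatives (compare
\cite{Malgrange}). What matters is that the constant does not depend on the root.

\begin{lem}\label{lem-division}
Let $\Delta\subset\co$ be a closed disc and $m\ge1$. There is a constant $C$ such that, for all
$a\in\Delta$ and $u\in C^m(\Delta)$,
\[\|u\|_{C^{m-1}}\le C\,\|(y-a)u\|_{C^m}.\]
\end{lem}

\begin{proof}
Let $W=(y-a)u$, and assume $\|W\|_{C^m}\le1$. Write $W=P+R$, where $P$ is the Taylor polynomial of
$W$ at $a$, of degree $m-1$ in $y$ and $\bar y$. Since $u$ is $C^m$, the polynomial $P$ is
divisible by $y-a$, and the quotient has bounded coefficients. The derivatives of order $j\le m$ of
$R$ are at most $C|y-a|^{m-j}$. By the Leibniz rule, those of order $j\le m-1$ of $R/(y-a)$ are at
most $C|y-a|^{m-1-j}$.
\end{proof}

Let $\Phi$ be a transversely holomorphic $C^k$ equivalence from $\F$ to $\F'$. By \eqref{eq-beta},
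the image of $N$ is tangent to $\F$. So $N=v\,\vartheta$ for a $(0,1)$-form $\vartheta$ of class
$C^{k-1}$ outside the origin. Put $\kappa=1/(2\mu)$.

\begin{prop}\label{prop-estimate}
If $k\ge\max(1,\nu-1)$, then $|\vartheta|\le C/(\rho\delta)$. Moreover,
\[\int_{B(0,r)}|\vartheta|\,dV=O(r^{3/2})\qquad\text{and}\qquad I|\vartheta|\le C\rho^{-3/2}.\]
\end{prop}

\begin{proof}
If $\nu=1$, then $|\vartheta|\le C/|v|\le C/\rho$. Let $\nu\ge2$, and fix a small closed disc
$\Delta$ centered at the origin of the $y$-plane. For small $x\neq0$, the coefficients of
$\vartheta(x,\cdot)$ belong to $C^{\nu-2}(\Delta)$. Those of
\[\vartheta\,\prod_{i=1}^\nu\big(y-y_{ji}(x)\big)=U_j^{-1}\,L_j\circ N\]
are bounded in this space, uniformly in $x$. Applying Lemma \ref{lem-division} $\nu-2$ times, we
remove any $\nu-2$ of the factors and are left with a uniformly bounded form. At a given point,
choose $j$ and the two remaining factors so that one of them has modulus $\rho$. The other has
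modulus at least $\delta$. This proves the first bound.

By \eqref{eq-loj} we also have $|\vartheta|\le C|z|^{-\mu}$. A weighted geometric mean of the two
bounds gives $|\vartheta|\le C|z|^{-1/2}(\rho\delta)^{\kappa-1}$. Hence
\[|\vartheta|\le C|z|^{-1/2}\delta^{2\kappa-2},\qquad
\rho\,|\vartheta|\le C|z|^{-1/2}\delta^{\kappa-1}.\]
The first of these, summed over dyadic shells by Lemma \ref{lem-potential}, bounds the integral
over $B(0,r)$. Finally, $\rho(z)\le\rho(\zeta)+C|z-\zeta|$, so
\[\rho(z)\,I|\vartheta|(z)\le C\int\frac1{|\zeta|^{1/2}}
\left(\frac{\delta(\zeta)^{\kappa-1}}{|z-\zeta|^3}+\frac{\delta(\zeta)^{2\kappa-2}}{|z-\zeta|^2}\right)dV(\zeta)
\le\frac{C}{|z|^{1/2}}\le\frac{C}{\rho(z)^{1/2}} .\qedhere\]
\end{proof}

\section{The proof of Theorem \ref{thmA}}\label{sec-A}

By Lemma \ref{lem-linear} and Corollary \ref{cor-transverse}, Theorem \ref{thmA} follows from the
next statement, which holds for elliptic foliations too.

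\begin{thm}\label{thm-straight}
Let $\Phi$ be a transversely holomorphic $C^k$ equivalence from $\F$ to $\F'$, with $d\Phi(0)=\id$
and $k\ge\max(1,\nu-1)$. Then there is an analytic equivalence $\Psi$ from $\F'$ to $\F$ such that
$\Psi(z)$ and $\Phi^{-1}(z)$ lie on the same leaf for all small $z\ne0$.
\end{thm}

In multiplicities one and two we need the following estimate in one variable.

\begin{lem}\label{lem-cauchy}
Let $A\ge1$, let $D\subset\co$ be a convex set of diameter at most $A$, and let $V:D\to\co^2$ be
$A$-Lipschitz. Suppose that, on the intersection of $D$ with any disc of radius $1/A$, either
$|V|\ge1/A$ or a component of $V$ is $A$-bilipschitz. Then, for $y\in D$,
\[\int_D\frac{d^2\eta}{|V(\eta)|}\le C,\qquad
\int_D\frac{d^2\eta}{|V(\eta)|\,|\eta-y|}\le C\Big(1+\log^+\frac1{|V(y)|}\Big),\]
where $d^2\eta$ is the area element and $C$ depends only on $A$.
\end{lem}

\begin{proof}
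By a change of variables, the integral of $1/|V|$ over $D\cap\{|\eta-y|\le r\}$ is at most $Cr$.
For $r\le|V(y)|/(2A)$ it is also at most $Cr^2/|V(y)|$. Now sum over dyadic values of $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-straight}]
Let $\Theta=\Phi^{-1}$. The antilinear part of $d\Phi\circ d\Theta=\id$ reads
$\db\Theta=-N(\Theta)\circ\partial\Theta$. So the form in \eqref{eq-theta} satisfies
$|\theta|\le C|\vartheta|\circ\Theta$. As $\Theta$ is bilipschitz, Proposition \ref{prop-estimate}
and Lemma \ref{lem-dbar} give a solution of $\db s=-\theta$ with
\begin{equation}\label{eq-s}
|s(z)|\le C\rho(w)^{-3/2},\qquad w=\Theta(z).
\end{equation}
By continuity this holds for all small $z\ne0$. It remains to check the hypothesis of Lemma
\ref{lem-slide}.

\smallskip\noindent\emph{Case $\nu\ge3$.}
On $B(w,\rho(w))$ we have $|v|\le C\rho(w)^3$. By \eqref{eq-s}, the trajectory of $w$ exists up to
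time $s(z)$ and has length at most $C\rho(w)^{3/2}$. Hence $\Psi(z)=z+o(|z|)$.

\smallskip
For the other two cases, fix a small $\varepsilon>0$. Choose $r\le\varepsilon$ such that
$|d\Theta-\id|\le\varepsilon$ on the closed bidisc of radius $r$. Fix $x$ with $0<|x|\le r$, and
put $\gamma(y)=\Theta(x,y)$ for $|y|\le r$. As a function of $y$, the solution $s$ satisfies
\begin{equation}\label{eq-line}
|\partial_{\bar y}s|\le\varepsilon/|v\circ\gamma| .
\end{equation}
The constants $c,C,K$ below are independent of $x$ and $\varepsilon$, and $C_\varepsilon$ is
independent of $x$. The resulting bounds extend to $x=0$, $y\ne0$ by continuity.

\smallskip\noindent\emph{Case $\nu=1$.}
The function $v_1\circ\gamma$ is uniformly bilipschitz. The Cauchy--Pompeiu formula,
\eqref{eq-line} and Lemma \ref{lem-cauchy} give
$|s|\le C_\varepsilon+C\varepsilon\log^+(1/|v\circ\gamma|)$ for $|y|\le r/2$. By \eqref{eq-loj},
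$s(z)=o(\log(1/|z|))$, which suffices.

\smallskip\noindent\emph{Case $\nu=2$.}
Here a direct use of \eqref{eq-line} loses a logarithm, so we first subtract an explicit solution.
Let $\rho_0>0$ be the minimum of $\rho\circ\gamma$, attained at $y_0$. Put $w_0=\gamma(y_0)$ and
$t=|y-y_0|$. Then
\begin{equation}\label{eq-t}
\rho_0\le\rho(\gamma(y))\le\rho_0+Ct,\qquad |\gamma(y)-w_0-(0,y-y_0)|\le\varepsilon t .
\end{equation}
Let $q$ be the quadratic part of $v_1$ at the origin, so that $q(0,y)=y^2$. Taylor's formula and
\eqref{eq-rho} give, for $|\zeta|\le Cr$,
\[v_1(w_0+\zeta)=q(\zeta)+O\big(\rho_0^2+\rho_0|\zeta|+r|\zeta|^2\big).\]
Thus there are $K\ge1$ and $c>0$ such that, whenever $t\ge K\rho_0$,
\[|v_1-(y-y_0)^2|\le t^2/2\quad\text{and}\quad|v|\le Ct^2\qquad\text{on }B(\gamma(y),ct).\]
For such $y$, the function $\sigma\mapsto L_1(\exp(\sigma v)(\gamma(y)))$ is defined on a disc
$|\sigma|<c/t$, and its derivative is within $t^2/2$ of $(y-y_0)^2$. So it is injective, and its
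image contains a disc of radius $ct$ around $L_1(\gamma(y))$. By \eqref{eq-t}, there is a unique
$s_0(y)$ in its domain such that
\begin{equation}\label{eq-s0}
L_1\big(\exp(s_0(y)v)(\gamma(y))\big)=L_1\big(w_0+(0,y-y_0)\big).
\end{equation}
The function $s_0$ is $C^1$, and $|s_0|\le C\varepsilon/t$.

Write \eqref{eq-s0} in a flow box, as in \eqref{eq-local}. Its right-hand side and $Z\circ\gamma$
are holomorphic in $y$, and $L_1(v)=v_1\neq0$. By the implicit function theorem,
$T\circ\gamma+s_0$ is holomorphic. Hence $s-s_0$ is holomorphic in $y$ for $t>K\rho_0$.

Let $\chi$ be a cut-off function equal to $0$ for $t\le K\rho_0$ and to $1$ for $t\ge2K\rho_0$,
with $|d\chi|\le C/\rho_0$. Then $\partial_{\bar y}(s-\chi s_0)$ is supported in
$\{t\le2K\rho_0\}$. It is bounded by $C\varepsilon/|v\circ\gamma|$, because
$|v\circ\gamma|\le C\rho_0^2$ on this set.

We claim that Lemma \ref{lem-cauchy} applies, with a uniform $A$, to
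\[V(\eta)=\rho_0^{-2}\,(v_1,v_2)\big(\gamma(y_0+\rho_0\eta)\big),\qquad
|\eta|\le4K,\quad|y_0+\rho_0\eta|\le r .\]
This map is uniformly Lipschitz by \eqref{eq-rho}. The product and the sum of $y-y_{j1}$ and
$y-y_{j2}$ are $v_j/U_j$ and its $y$-derivative. Hence $\rho\le C(|v|^{1/2}+|\partial_yv|)$. So at
each point $\eta_1$, either $|V(\eta_1)|\ge c$, or one of the numbers
$b_j=\rho_0^{-1}(\partial_yv_j)(\gamma(y_0+\rho_0\eta_1))$ has modulus at least $c$. The real
differential of $V_j$ at $\eta$ differs from multiplication by $b_j$ by
$O(\varepsilon+|\eta-\eta_1|)$. The claim follows.

Now apply the Cauchy--Pompeiu formula to $s-\chi s_0$ on $|y|\le r$, at a point with $|y|\le r/2$.
By \eqref{eq-t} we have $|\chi s_0|\le C\varepsilon/(\rho\circ\gamma)$, so the boundary term is at
most $C_\varepsilon$. By Lemma \ref{lem-cauchy}, the area term is at most
$C\varepsilon\rho_0^{-1}(1+\log^+(\rho_0^2/|v\circ\gamma|))$ if $t\le4K\rho_0$, and at most
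$C\varepsilon/t$ otherwise. Put $\Lambda=\max(1,\rho(w)^2/|v(w)|)$. As $\varepsilon$ is arbitrary
and $\rho(w)\to0$ when $z\to0$, we obtain
\[\rho(w)\,|s(z)|=o(1+\log\Lambda).\]
On $B(w,\rho(w))$ we have $|dv|\le C\rho(w)$. By Gronwall's inequality, as long as it stays in this
ball, the trajectory of $w$ up to time $s(z)$ has length at most
\[|s(z)|\,|v(w)|\,e^{C\rho(w)|s(z)|}\le
o(1)\,\rho(w)\,\frac{(1+\log\Lambda)(e\Lambda)^{1/2}}{\Lambda}=o(\rho(w)).\]
So it never leaves the ball, and again $\Psi(z)=z+o(|z|)$.
\end{proof}

\begin{cor}\label{cor-functions}
Let $g,g':(\co^2,0)\to(\co,0)$ be holomorphic germs, and suppose that the reduced curve $g=0$ has
multiplicity $n\ge2$. If $g=g'\circ\Phi$ for a germ $\Phi$ of $C^k$ diffeomorphism of $(\co^2,0)$
with $k\ge\max(1,n-2)$, then $g'=g\circ\Psi$ for a germ of biholomorphism $\Psi$.
\end{cor}

\begin{proof}
If $f$ is a reduced equation of the curve, the foliation by the levels of $g$ is defined by
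$f\,dg/g$. It is singular, of multiplicity $n-1$. Comparing the initial forms of $g$ and $g'$
excludes the antilinear case of Lemma \ref{lem-linear}. The equivalence $\Phi$ is transversely
holomorphic, so Theorem \ref{thm-straight} applies. It gives $g\circ\Psi=g\circ\Phi^{-1}$.
\end{proof}

\section{The proof of Theorem \ref{thmB}}\label{sec-B}

We use a weighted form of the vector field of Kuo \cite{Kuo}, as in \cite{RuasSaia}. Let
$n=\nu+1\ge4$, and give $x$ and $y$ the weights $1$ and $2$. For $0\le t\le1$ put
\[f_t=y^n+x^{2n}+t\,x^{2n-2}y^{n-2}=\prod_{j=1}^nf_{j,t},\qquad
f_{j,t}=y-x^2u_j(tx^{2n-6}),\]
where the $u_j(a)$ are the roots of $u^n+au^{n-2}+1$, which are holomorphic for small $a$. Let
$\lambda_2=\dots=\lambda_n=1$, and let $\lambda_1$ be non-real and close to $1$. Consider the
integrable holomorphic form in $(x,y,t)$
\begin{equation}\label{eq-family}
f_t\sum_j\lambda_j\frac{df_{j,t}}{f_{j,t}}=A\,dx+B\,dy+H\,dt ,
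\end{equation}
and let $\F_t$ be defined by $A\,dx+B\,dy$.

The weighted orders of $A$ and $B$ are $2n-1$ and $2n-2$, and that of $H$ is at least $4n-6$. The
weighted initial parts of $A$ and $B$ do not depend on $t$. They are close to $2nx^{2n-1}$ and
$ny^{n-1}$, so their only common zero is the origin. Thus $\F_t$ has an isolated singularity, of
multiplicity $n-1=\nu$. In the chart $y=x^2u$ of the second blow-up it has a singularity with
eigenvalue ratio $-\lambda_2/(2\sum\lambda_j)$, which is not real. By Lemma \ref{lem-cremer},
$\F_t$ is not elliptic.

Put $R=(|x|^4+|y|^2)^{1/4}$ and
\[X=-H\,\frac{R^2\bar A\,\partial_x+R^4\bar B\,\partial_y}{R^2|A|^2+R^4|B|^2}.\]
The denominator is comparable to $R^{4n}$. So the components of $X$ are $O(R^{2n-5})$ and
$O(R^{2n-4})$. By weighted rescaling, each differentiation costs at most a factor $R^{-2}$. Hence
all derivatives of order at most $n-3$ are $O(R)$, and $X$ extends by zero to a $C^{n-3}$ vector
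field. The field $\partial_t+X$ lies in the kernel of \eqref{eq-family}. Its time-one map is
therefore a $C^{\nu-2}$ equivalence from $\F_0$ to $\F_1$.

On any formal branch not contained in $f_t=0$, the form $\sum\lambda_j\,df_{j,t}/f_{j,t}$ has a
residue with positive real part. So the separatrices of $\F_t$ are exactly the branches of
$f_t=0$. The polynomial $f_0$ is quasi-homogeneous, so its Milnor and Tjurina numbers agree. On the
other hand,
\[2nf_1-x\,\partial_xf_1-2y\,\partial_yf_1=(6-2n)\,x^{2n-2}y^{n-2}.\]
The monomials $x^iy^j$ with $i\le2n-2$ and $j\le n-2$ form a basis of the Milnor algebra of $f_0$.
Hence they form a basis of that of the semi-quasi-homogeneous function $f_1$ \cite[\S12]{AGV}. So
$f_1$ is not in its Jacobian ideal, and its Milnor and Tjurina numbers differ. These numbers are
formal invariants of a curve, unchanged by conjugation. Thus $\F_1$ is formally equivalent neither
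to $\F_0$ nor to $\overline{\F_0}$. \qed

\medskip
With $\lambda_1=1$ the flow above preserves $f_t$. So the bound of Corollary \ref{cor-functions} is
also optimal, for every $n\ge4$.

\section{The proof of Theorem \ref{thmC}}\label{sec-C}

Now $\Phi$ need not be transversely holomorphic, and we first correct it. Normalize the exponents
so that $1=\lambda_1\le\lambda_j$ for all $j$. Put
\[f=\prod f_j,\qquad \tau=\sum\lambda_j\log f_j,\qquad \Pi=2\pi i\sum\ze\lambda_j .\]
The function $\tau$ is defined modulo $\Pi$, and $|e^\tau|\le C|f|$. On a holomorphic arc $\gamma$
through $0$ that is not contained in $f=0$, the form $d\tau$ has a simple pole with positive
residue. It follows that $f\,d\tau$ has an isolated zero, so we may take $\omega=f\,d\tau$. It also
follows that $\ord(f\circ\gamma)\ge\ord\gamma+\ord(v\circ\gamma)$. By the valuative criterion for
integral dependence,
\begin{equation}\label{eq-f}
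|f|\le C|z|\,|v| .
\end{equation}
Let $\Phi$ be a $C^k$ equivalence from $\F$ to $\F'$, with $d\Phi(0)=\id$ and $k=4\mu$.

\begin{lem}\label{lem-N}
We have $|N|\le C|v|$.
\end{lem}

\begin{proof}
Let $P,Q$ be the components of $v$. In $\co\{z,\bar z\}$, the regular sequence
$P,Q,\bar P,\bar Q$ generates an ideal $\mathfrak a$. This ideal contains all monomials of degree
$\mu$ in $z$ alone or in $\bar z$ alone. So $\mathfrak a^3$ contains all monomials of degree
$4\mu$.

Let $N_0$ be the Taylor polynomial of $N$ of degree $k-1$. By \eqref{eq-beta}, $\omega(Nv)=0$.
Hence $\omega(N_0v)$ has order at least $k$, and belongs to $\mathfrak a^3$. Now $\omega(N_0v)$ is
a combination of $P\bar P,P\bar Q,Q\bar P,Q\bar Q$ whose coefficients are, up to sign, the entries
of $N_0$. Since a regular sequence is quasi-regular, these entries lie in $\mathfrak a$. Thus
$|N_0|\le C|v|$. Finally, $|N-N_0|\le C|z|^\mu\le C|v|$.
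\end{proof}

\begin{lem}\label{lem-eta}
There is a $\Pi$-periodic $C^2$ function $\eta$ on a left half-plane, with
$|\eta(\tau)|+|d\eta(\tau)|\le C|e^\tau|$, such that $(\tau+\eta(\tau))\circ\Phi^{-1}$ is locally
holomorphic outside $\Phi(\{f=0\})$.
\end{lem}

\begin{proof}
By \eqref{eq-beltrami}, the function $b=\beta\bar f/f$ is the Beltrami coefficient of the
transverse maps of $\Phi$ in the coordinate $\tau$. We claim that $b=m(\tau)$ near $0$, for a
$\Pi$-periodic function $m$.

Take an embedded resolution of $f=0$. At each point of the exceptional divisor there are
coordinates in which $\tau=a_1\log u_1+a_2\log u_2$, with $a_1>0$ and $a_2\ge0$. Remove the total
transform of $f=0$ from a small bidisc. In logarithmic coordinates, the universal cover of what
remains is a convex domain on which $\tau$ is linear. So $\tau$ has connected fibers there, and
$b=m(\tau)$ for a function $m$ on a left half-plane with periods $2\pi ia_1$ and $2\pi ia_2$.

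At nearby points of the divisor, these functions agree on a left half-plane up to a translation in
$\Pi$. As the divisor is connected, their germs at $\operatorname{Re}\tau=-\infty$ all have the
same periods. These include each $2\pi i\lambda_j$, as one sees at the point where the $j$-th
separatrix meets the divisor. The germs therefore coincide, and the claim follows by compactness.

On a small transversal to $f_1=0$, at a point near $0$, the function $t=e^\tau$ is a coordinate.
There $\Phi$ induces a $C^k$ transverse map $h_0$, with Beltrami coefficient
$m(\log t)\,t/\bar t$. This coefficient vanishes at $t=0$, because $|\beta|$ vanishes on the
separatrices by Lemma \ref{lem-integral}. Restrict $h_0$ to a small round disc centered at $0$, and
compose it with a Riemann map of its image onto a round disc centered at $0$. We obtain a map $h$,
which we normalize by $h(0)=0$ and $dh(0)=\id$.

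For $p\in\Pi$, the rotation $t\mapsto e^pt$ preserves the Beltrami differential of $h$. Its
conjugate by $h$ is thus a conformal automorphism of a round disc, fixing the center with
derivative $e^p$. So $h(e^pt)=e^ph(t)$. Put $\eta(\tau)=\log(h(e^\tau)/e^\tau)$. This function is
$\Pi$-periodic, and the estimates hold because $h$ is $C^2$. The map $\tau+\eta(\tau)$ has Beltrami
coefficient $m$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Take the $y$-axis of Section \ref{sec-polar} transverse to $f=0$, and include the roots of $f$ in
the definition of $\delta$. Then \eqref{eq-rho} and Lemma \ref{lem-potential} remain valid, and
$|df|\le C|f|/\delta$.

For $0\le\sigma\le1$, define $\eta_\sigma$ on a left half-plane by
$\eta_\sigma(\tau+\sigma\eta(\tau))=\eta(\tau)$. These functions are $\Pi$-periodic and satisfy the
same estimates as $\eta$. Write $\omega=A\,dx+B\,dy$ and set
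\[X_\sigma=\eta_\sigma(\tau)\,f\,\frac{\bar A\,\partial_x+\bar B\,\partial_y}{|A|^2+|B|^2},\]
so that $d\tau(X_\sigma)=\eta_\sigma(\tau)$. Since $|\eta_\sigma\circ\tau|\le C|f|$ and
$|d(\eta_\sigma\circ\tau)|\le C|v|$, we have
\[|X_\sigma|\le C\frac{|f|^2}{|v|},\qquad
|dX_\sigma|\le C\Big(|f|+\frac{|f|\,|df|}{|v|}+\frac{|f|^2|dv|}{|v|^2}\Big).\]
By \eqref{eq-f}, $X_\sigma$ extends to a $C^1$ vector field whose $1$-jet vanishes on $f=0$, and
$|X_\sigma|\le C|v|$. Moreover $|dX_\sigma|/|v|$ is at most $C|z|^2/\delta$, and also at most
$C|z|^{-\mu}$. A weighted geometric mean gives
\begin{equation}\label{eq-dX}
|dX_\sigma|\le C\,|v|\,\delta^{\kappa-1}.
\end{equation}

Let $\Xi_\sigma$ be the $C^1$ isotopy generated by $X_\sigma$. It fixes $f=0$ pointwise and
satisfies $\tau\circ\Xi_\sigma=\tau+\sigma\eta(\tau)$. So it preserves $\F$. By Lemma
\ref{lem-eta}, the equivalence $\Theta=\Xi_1\circ\Phi^{-1}$ from $\F'$ to $\F$ is transversely
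holomorphic off the separatrices. Being $C^1$, it is so everywhere.

The maps $\Xi_\sigma$ are uniformly bilipschitz, and $|v\circ\Xi_\sigma|$ is comparable to $|v|$
because $|X_\sigma|\le C|v|$. We also have
\[|\db\Theta|\circ\Phi\le C\big(|N|+|d\Xi_1-\id|\big),\qquad
|d\Xi_1-\id|\le C\int_0^1|dX_\sigma|\circ\Xi_\sigma\,d\sigma .\]
By Lemma \ref{lem-N} and \eqref{eq-dX}, the form in \eqref{eq-theta} satisfies
\[|\theta|\circ\Phi\le C+C\int_0^1(\delta\circ\Xi_\sigma)^{\kappa-1}\,d\sigma .\]
Lemma \ref{lem-potential} and a bilipschitz change of variables show that $I|\theta|$ is bounded.
Evaluating it at the origin gives $\int_{B(0,r)}|\theta|\,dV=O(r^3)$. Lemma \ref{lem-dbar} now
yields a bounded solution of $\db s=-\theta$, and Lemma \ref{lem-slide} yields an analytic
equivalence from $\F'$ to $\F$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
If $\F$ is not elliptic, both assertions follow from Theorem \ref{thmA}, since $\F$ and
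$\overline\F$ are equisingular. If $\F$ is elliptic, it is a generalized curve by Lemma
\ref{lem-cremer}, and (1) follows from Theorem \ref{thm-cls}. In this case (2) follows from Lemma
\ref{lem-cremer} and Theorem \ref{thmC}.
\end{proof}

\end{document}
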